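\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title{Symplectic Fillings of Real Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Eliashberg's conjecture that the standard contact structure on \(\R P^{2n-1}\) has no exact symplectic filling when \(n\geq3\). In fact every strong filling contains a sphere of positive area and positive Chern number. The obstruction comes from comparing a filling with the orbifold disc \(D^{2n}/\{\pm1\}\) by means of Kawasaki's index theorems. For \(\R P^7\) those theorems determine a Pontryagin class but give no contradiction, and we complete the argument with quantum Steenrod operations.
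\end{abstract}

\maketitle

A strong filling of a closed contact manifold \((Y,\xi)\) is a compact symplectic manifold \((W,\omega)\) with boundary \(Y\) such that near \(Y\) we have \(\omega=d\alpha\), where \(\ker(\alpha|_Y)=\xi\) and the vector field \(\omega\)-dual to \(\alpha\) points outward. The filling is exact if \(\alpha\) extends to a primitive of \(\omega\) on all of \(W\). The space \(\R P^{2n-1}\) inherits a standard contact structure from the unit sphere in \(\C^n\). It is strongly filled by the disc bundle of \(\mathcal O(-2)\to\C P^{n-1}\). When \(n=2\) it also has an exact filling, the cotangent disc bundle of \(S^2\).

For \(n\geq 3\) there is a homological obstruction to Stein fillings, and Eliashberg conjectured that there are no exact fillings either (see \cite{EKP,Z}). Ghiggini and Niederkr\"uger \cite{GN} proved this for odd \(n\) by studying holomorphic spheres in a compactification. Zhou \cite{Z} proved it whenever \(n\) is not a power of two. He used symplectic cohomology to bound the Betti numbers of a filling, and then showed that the bound is incompatible with the Chern classes of the contact structure. Those classes vanish when \(n\) is a power of two. To our knowledge the conjecture has remained open in all of these cases, that is, for \(\R P^7,\R P^{15},\R P^{31},\dots\). We prove

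\begin{main}\label{A}
Let \(n\geq3\) and let \((W,\omega)\) be a strong filling of the standard contact \(\R P^{2n-1}\). Then there is a class \(B\in\pi_2(W)\) with \(\omega(B)>0\) and \(c_1(B)>0\).
\end{main}

In \(\mathcal O(-2)\) one can take for \(B\) a line in the zero section, which has Chern number \(n-2\). Theorem \ref{A} immediately implies the conjecture.

\begin{maincor}\label{B}
For \(n\geq3\) the standard contact \(\R P^{2n-1}\) has no exact filling. More generally, it has no strong filling such that \(\omega\) or \(c_1\) vanishes on \(\pi_2\).
\end{maincor}

Collapsing the Reeb orbits on the boundary turns a filling into a closed manifold, and we obtain Theorem \ref{A} from the following more precise statement.

\begin{main}\label{C}
Let \(X^{2n}\), \(n\geq3\), be a closed connected symplectic manifold. Let \(D\subset X\) be a submanifold which is symplectomorphic to \(\C P^{n-1}\) with a Fubini-Study form and has normal bundle of degree \(2\). Then \(X\) has a nonzero three point, genus zero Gromov-Witten invariant in a class \(B\) with \(D\cdot B=0\) and \(c_1(B)>0\).
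\end{main}

Our use of orbifolds follows Goodman \cite{G}, who computed Kreck-Stolz invariants of the nonnegatively curved 7-manifolds of \cite{GKS} by filling them with orbifold disc bundles and evaluating the singular terms of the index theorem. Here the orbifold filling is \(D^{2n}/\{\pm1\}\). Its singular point contributes \(1/2\) to the Euler characteristic, \(0\) to the signature and \(2^{-n-1}\) to the Todd genus. A smooth filling has to make up for these terms with its Chern numbers.

We show that a counterexample to Theorem \ref{C} would leave only one Chern class undetermined. The signature then fixes that class, and the Todd genus fails to be an integer unless \(n=4\). For \(n=4\) the value of the class forces a reduced power operation modulo \(3\) to be nonzero, whereas the quantum product forces it to vanish.

Several other ingredients have precedents. The compactification and the use of lines in \(D\) go back to McDuff \cite{M} and appear in \cite{GN}. For exact fillings, the bound on Betti numbers in Lemma \ref{rank} is due to Zhou \cite{Z}; we give a different proof which applies in the generality of Theorem \ref{C}. Hu \cite{Hu} and Su \cite{Su} used the signature and Riemann-Roch theorems together to study closed almost complex manifolds of total Betti number three. The method of determining a quantum Steenrod operation from the quantum connection is due to Seidel and Wilkins \cite{SW}.

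Section \ref{pre} collects the results we quote. In Section \ref{curves} we describe the holomorphic spheres which meet \(D\) at most twice, and in Section \ref{coho} we use them to find the rational cohomology of a counterexample. Section \ref{char} compares its characteristic numbers with those of the orbifold. The theorems are proved in Section \ref{proof}, using one lemma on the case \(n=4\) which is established in Section \ref{power}.

\section{Preliminaries}\label{pre}

\subsection{Compactifications}\label{cap}
Let \(W\) be a strong filling of \(\R P^{2n-1}\), which we may take to be connected. The symplectization of \(\R P^{2n-1}\) is \((\C^n\setminus\{0\})/\{\pm1\}\), and a collar of \(\partial W\) is symplectomorphic to an inner collar of a starshaped hypersurface there. Attach to \(W\) the region between that hypersurface and the image of a large round sphere, and collapse the Hopf circles in the new boundary \cite{L}. The result is a pair \((X,D)\) as in Theorem \ref{C}, and \(X\setminus D\) deformation retracts onto \(W\).

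The same construction applied to the orbifold filling \(D^{2n}/\{\pm1\}\) gives the weighted projective space
\[X_0=\C P(1,\dots,1,2).\]
It is a complex orbifold whose only singular point is modeled on \(\C^n/\{\pm1\}\). The last coordinate vanishes along a copy of \(D\) with normal bundle \(\mathcal O(2)\).

From now on \((X,D)\) is any pair as in Theorem \ref{C}. We also write \(D\) for the Poincar\'e dual class, \(\pt\in H^{2n}(X,\Z)\) for the dual of a point, and \((a,b)=\int_Xab\). Powers and juxtaposition denote cup products. For \(1\leq j\leq n\), the class \(D^j\) is \(2^{j-1}\) times the dual of a linear subspace \(\C P^{n-j}\subset D\). In particular \(D^n=2^{n-1}\pt\). We call \(D\cdot B\) the \emph{degree} of \(B\in H_2(X,\Z)\). The class \(\ell\) of a line in \(D\) has degree \(2\), and \(c_1(\ell)=n+2\).

By the symplectic neighborhood theorem we can fix a compatible almost complex structure \(J\) such that a neighborhood of \(D\) is biholomorphic to a neighborhood of the zero section in \(\mathcal O(2)\). A \(J\)-holomorphic sphere which is not contained in \(D\) meets \(D\) in finitely many points, each with positive multiplicity. A nonconstant sphere contained in \(D\) has positive even degree, and has degree \(2\) only if it is a line.

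\subsection{Quantum cohomology}\label{gw}
For \(B\in H_2(X,\Z)\) let \(\langle a,b,c\rangle_B\in\Q\) be the genus zero Gromov-Witten invariant. See \cite{FO,LT,HS} for general \(X\) and \cite{MS} for the semipositive case. Define \((a*b)_B\in H^{|a|+|b|-2c_1(B)}(X,\Q)\) by \(((a*b)_B,c)=\langle a,b,c\rangle_B\). Then \((a*b)_0=ab\). We use two standard properties of the invariants.

\begin{enumerate}
\item[(G1)] Suppose that some of the three classes are dual to closed oriented submanifolds. If no stable \(J\)-holomorphic map of class \(B\) meets all of those submanifolds, the invariant is zero.
\item[(G2)] Suppose that all three classes are dual to submanifolds. Suppose also that every stable map of class \(B\) sending the marked points to those submanifolds is an embedded regular sphere, at which the evaluation map is transverse to them. Then the invariant is the signed count of these maps. The sign is positive if, near the image, \(J\) is integrable and the submanifolds are complex.
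\end{enumerate}

Let \(\Lambda\) be the field of series \(\sum a_iT^{r_i}\) with \(a_i\in\Q\) and real \(r_i\to\infty\). Since no stable map has negative degree,
\[a*b=\sum_B(a*b)_B\,T^{\omega(B)}q^{D\cdot B}\]
defines a product on \(H^*(X,\Lambda)[[q]]\). It is associative and graded commutative, and \((a*b,c)=(a,b*c)\).

If \(X\) is monotone, meaning that \(c_1\) is a positive multiple of \([\omega]\), the sum is finite and we set \(T=1\). The product is then defined over \(\Z\) and over \(\F_p\), compatibly with change of coefficients, and (G1) continues to hold.

\subsection{Index theorems}
The index theorems for a closed orbifold involve an integral over its inertia orbifold. For \(X_0\) this consists of \(X_0\) itself and one point with isotropy group \(\Z_2\), whose generator acts on the normal space \(\C^n\) by \(-1\). The point contributes \(\frac12\det_\C(1-(-1))^{-1}=2^{-n-1}\) to the index of the Dolbeault complex. It contributes a multiple of \(\cot^n(\pi/2)=0\) to the signature, and \(\frac12\) to the Euler characteristic. Thus the theorems of Kawasaki and Satake take the following form.

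\begin{thm}\cite{K1,K2,Sa}\label{index}
\[\chi(X_0,\mathcal O)=\int_{X_0}\Td+\frac1{2^{n+1}},\qquad \sign(X_0)=\int_{X_0}L,\qquad \chi(X_0)=\int_{X_0}c_n+\frac12.\]
\end{thm}

The characteristic classes are those of the orbifold tangent bundle. The signature and Euler characteristic are those of \(H^*(X_0,\Q)=\Q[D]/(D^{n+1})\).

\subsection{Steenrod operations}\label{steenrod}
Let \(S=H^*(B\Z_3,\F_3)\), the product of a polynomial algebra on a class \(t\) of degree \(2\) and an exterior algebra on a class of degree \(1\). The total Steenrod power of \(a\in H^*(X,\F_3)\) is an element \(\St(a)\in H^*(X,\F_3)\otimes S\) of degree \(3|a|\). It is additive in \(a\). Up to sign, its coefficients are the reduced powers \(\mathcal P^ia\) and their Bocksteins. If \(|a|=4\), the coefficient of \(t^2\) is \(\pm\mathcal P^1a\). On a closed oriented 8-manifold the Wu formula modulo \(3\) \cite{H} states that
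\begin{equation}\label{wu}\mathcal P^1a=p_1a\qquad\text{for }|a|=4.\end{equation}

We need the quantum version of \(\St\) only when \(X\) is monotone and \([\omega]\) is a multiple of \(D\). We state it with the Novikov variable of a class \(B\) specialized to \(q^{D\cdot B}\).

\begin{thm}\cite{SW}\label{qst}
To each \(a\in H^*(X,\F_3)\) of even degree there is associated an \(S[q]\)-linear endomorphism \(Q\Sigma_a\) of \(H^*(X,\F_3)\otimes S[q]\), of degree \(3|a|\), with \(Q\Sigma_0=0\) and the following properties.
\begin{enumerate}
\item Modulo \(q\), \(Q\Sigma_a\) is the cup product with \(\St(a)\).
\item \(Q\Sigma_aQ\Sigma_b=\sum_Bq^{3D\cdot B}\,Q\Sigma_{(a*b)_B}\).
\item \(Q\Sigma_a\) commutes with the quantum connection \(\nabla=tq\partial_q+D*\).
\end{enumerate}
\end{thm}

\section{Curves of Low Degree}\label{curves}

In this section we compute the Gromov-Witten invariants which can be read off from intersections with \(D\).

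\begin{lem}\label{low}
Let \(B\in H_2(X,\Z)\) be nonzero and let \(1\leq i,j\leq n\).
\begin{enumerate}
\item If \(B\) has degree \(0\), then \((D^i*a)_B=0\) for all \(a\).
\item If \(B\) has degree \(1\) and \(i+j\geq n+2\), then \((D^i*D^j)_B=0\).
\item If \(B\) has degree \(2\), then \(\langle D^2,\pt,\pt\rangle_B\) is \(2\) for \(B=\ell\) and \(0\) otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
A nonconstant stable map of degree \(0\) is disjoint from \(D\), so (1) follows from (G1). The image of a stable map of degree \(1\) meets \(D\) in a single point. If \(i+j\geq n+2\) then \((n-i)+(n-j)<n-1\), so \(D\) contains disjoint linear subspaces \(\C P^{n-i}\) and \(\C P^{n-j}\). No such map meets both, which proves (2).

For (3), choose a hyperplane \(H\subset D\) and distinct points \(a,b\in D\setminus H\). Consider a stable map of degree \(2\) sending its marked points to \(H\), \(a\) and \(b\). Its image contains three distinct points of \(D\), so one component is a line in \(D\). Every other nonconstant component would have degree \(0\) and miss \(D\). Since the image is connected there are none. The marked points have distinct images, so by stability there are no constant components either. Thus the map is the line through \(a\) and \(b\), marked at \(a\), \(b\) and its intersection \(c\) with \(H\).

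The restriction of \(TX\) to the line is \(\mathcal O(2)\oplus\mathcal O(1)^{n-2}\oplus\mathcal O(2)\). The summands are the tangent bundle of the line, its normal bundle in \(D\), and the normal bundle of \(D\). Hence the line is regular, and the space of three pointed maps has complex dimension \(2n+2\) there. This is the codimension of \(H\times\{a\}\times\{b\}\) in \(X^3\).

To check transversality, take a holomorphic section which vanishes at \(a\) and \(b\) and is tangent to \(H\) at \(c\). Its last component has three zeros and its middle components have two, so they vanish. The section is then tangent to the line, which is transverse to \(H\) in \(D\). It therefore has three zeros and vanishes identically. By (G2) the line counts \(+1\). Finally, \(D^2\) is twice the dual of \(H\).
\end{proof}

\section{Cohomology of the Compactification}\label{coho}

For the rest of the paper, except in the proof of Theorem \ref{A}, we suppose that \((X,D)\) is a counterexample to Theorem \ref{C}. That is,
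\begin{equation}\label{hyp}(a*b)_B=0\quad\text{whenever }D\cdot B=0\text{ and }c_1(B)>0.\end{equation}

Since \(D^n\neq0\), the intersection pairing is nondegenerate on the subring generated by \(D\). Let \(P\) be its orthogonal complement, so that
\begin{equation}\label{split}H^*(X,\Q)=\Q[D]/(D^{n+1})\oplus P.\end{equation}
The pairing is nondegenerate on \(P\). The restriction to \(D\) of a class \(y\in P\) pairs trivially with every power of the hyperplane class, so it vanishes. In particular \(Dy=0\).

\begin{lem}\label{rank}
\(\dim P\leq1\).
\end{lem}

\begin{proof}
Let \(a\circ b\) be the value of \(a*b\) at \(q=0\). This is an associative product on \(H^*(X,\Lambda)\). By \eqref{hyp}, every component of \(a\circ b\) lies in cohomological degree at least \(|a|+|b|\). By Lemma \ref{low}(1), \(D^j\circ a=D^ja\). It follows that
\begin{equation}\label{ideal}D(e\circ y)=e\circ(Dy)=0\qquad\text{for all }e\in H^*(X,\Lambda),\ y\in P.\end{equation}

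For \(y\in P\) and \(2\leq j\leq n\) define \(y_1,e_j,z\in H^*(X,\Lambda)\) by
\begin{align*}
D*y&=qy_1+O(q^2),\\
D*D^{j-1}&=D^j+qe_j+O(q^2),\\
D^2*D^n&=q^2z+O(q^3).
\end{align*}
The last expansion has no linear term by Lemma \ref{low}(2). The classes \(e_j\) and \(z\) are even. Associativity gives
\[D^j*y=q\left(D^{j-1}y_1-e_j\circ y\right)+O(q^2).\]
For \(y,y'\in P\) we compare the coefficients of \(q^2\) in the identity
\[(D^2*y,\,D^n*y')=(D^2*D^n*y,\,y').\]
The two mixed terms on the left vanish by \eqref{ideal}, leaving
\[(Dy_1,D^{n-1}y_1')+(e_2\circ y,e_n\circ y')=(z\circ y,y').\]
With \(u=z-e_2\circ e_n\) this reads
\begin{equation}\label{rankone}(u\circ y,y')=2^{n-1}(y_1,\pt)(y_1',\pt).\end{equation}
The right side is a bilinear form of rank at most one on \(P\otimes\Lambda\). It remains to show that the left side is nondegenerate.

We compute the component \(u_0=(u,\pt)\) of \(u\) in \(H^0(X,\Lambda)\). Since \(n\geq3\) we have \((n-1)+n\geq n+2\), and Lemma \ref{low}(2) shows that \(\langle D,D^{n-1},\pt\rangle_B=0\) for all \(B\) of degree \(1\). So \(e_n\) has no component in \(H^0\). Therefore \(e_n\circ\pt=e_n\,\pt=0\) and \((e_2\circ e_n,\pt)=0\). By Lemma \ref{low}(3),
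\[u_0=(z,\pt)=2^nT^{\omega(\ell)}\neq0.\]
For homogeneous \(y\), the class \(u\circ y\) equals \(u_0y\) plus terms of higher cohomological degree. The same is true of its orthogonal projection to \(P\otimes\Lambda\). That projection thus defines an automorphism of \(P\otimes\Lambda\), and the left side of \eqref{rankone} is nondegenerate.
\end{proof}

\begin{lem}\label{ring}
\(X\) is monotone, with \(c_1=\frac{n+2}2D\) rationally, and \(n\) is even. There is a class \(x\in H^n(X,\Z)\) with \(D*\pt=qx\). It spans \(P\) and satisfies \(x^2=2\,\pt\).
\end{lem}

\begin{proof}
By Lemma \ref{rank} and Poincar\'e duality, \(P\subset H^n(X,\Q)\). Since \(n\geq3\), it follows that \(H^2(X,\Q)\) is spanned by \(D\). Evaluating on \(\ell\) shows that \([\omega]\) is a positive multiple of \(D\) and that \(c_1=\frac{n+2}2D\). So \(X\) is monotone, and the quantum product is homogeneous with \(|q|=n+2\).

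Homogeneity implies \(D*D=D^2\), and \(D*\pt=qx\) for some \(x\in H^n(X,\Z)\). By Lemma \ref{low}(3),
\[q^2(x,x)=(D*\pt,D*\pt)=(D^2*\pt,\pt)=2q^2.\]
Hence \(x^2=2\,\pt\), so \(n\) is even. Now \(n/2\geq2\), and Lemma \ref{low}(2) gives
\[(x,D^{n/2})=\sum_{D\cdot B=1}\langle D,\pt,D^{n/2}\rangle_B=0.\]
Thus \(x\) is a nonzero element of \(P\).
\end{proof}

\section{Characteristic Numbers from the Orbifold Filling}\label{char}

In this section we compare \(X\) with \(X_0\). Write \(n=2l\). Using \eqref{split} we regard \(H^*(X_0,\Q)\) as a subring of \(H^*(X,\Q)\). This is compatible with integration, since \(D^n\) has integral \(2^{n-1}\) on both spaces. By Lemma \ref{ring},
\begin{equation}\label{diff}\chi(X)-\chi(X_0)=1\qquad\text{and}\qquad\sign(X)-\sign(X_0)=1.\end{equation}

\begin{lem}\label{chern}
There is a number \(\lambda\in\Q\) such that
\[c(TX)=c(TX_0)\left(1+\lambda x+\tfrac32\pt\right).\]
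\end{lem}

\begin{proof}
The two tangent bundles have isomorphic restrictions to \(D\). The kernel of restriction to \(D\) is spanned by \(x\) and \(\pt\), so \(c(TX)-c(TX_0)=\lambda x+\mu\,\pt\) for some \(\lambda,\mu\in\Q\). Both \(x\) and \(\pt\) are annihilated by \(D\), so \(c(TX)=c(TX_0)(1+\lambda x+\mu\,\pt)\). By Theorem \ref{index} and \eqref{diff},
\[\mu=\chi(X)-\left(\chi(X_0)-\tfrac12\right)=\tfrac32.\qedhere\]
\end{proof}

Define \(\beta_j\) by \(z/(e^z-1)=\sum_j\beta_jz^j\). Then \(\beta_j=0\) for odd \(j\geq3\), and for even \(j\geq2\)
\begin{equation}\label{zeta}\beta_j=(-1)^{j/2+1}\frac{2\zeta(j)}{(2\pi)^j}.\end{equation}

\begin{lem}\label{numbers}
The number \(\lambda\) satisfies
\begin{equation}\label{sig}
\left((2^l-2)^2\beta_l^2+(2^n-2)\beta_n\right)\lambda^2-\tfrac32(2^n-2)\beta_n=2^{-n}
\end{equation}
and
\begin{equation}\label{todd}
\tau:=(\beta_l^2-\beta_n)\lambda^2+\tfrac32\beta_n\equiv2^{-n-1}\mod\Z.
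\end{equation}
\end{lem}

\begin{proof}
Let \(K\) be the multiplicative class of a power series \(f\) with \(\log f(z)=\sum_{j\geq1}\kappa_jz^j/j\). If a total Chern class \(c\) has Newton classes \(s_j\), then
\[\log c=\sum_j(-1)^{j-1}s_j/j\qquad\text{and}\qquad\log K(c)=\sum_j\kappa_js_j/j.\]
For \(c=1+\lambda x+\frac32\pt\) we have \(\log c=\lambda x+(\frac32-\lambda^2)\pt\). Thus \(s_l/l=\pm\lambda x\) and \(s_n/n=(\lambda^2-\frac32)\pt\), and the other \(s_j\) vanish. The class \(K(c)-1\) is annihilated by \(D\), so Lemma \ref{chern} gives
\begin{equation}\label{genus}\int_XK-\int_{X_0}K=\int_XK(c)=(\kappa_l^2+\kappa_n)\lambda^2-\tfrac32\kappa_n.\end{equation}

For the \(L\) class, \(f(z)=z/\tanh z\) and \(zf'/f=1-2z/\sinh 2z\). Hence \(\kappa_j=2^j(2^j-2)\beta_j\) for \(j\geq2\). By the signature theorem for \(X\), Theorem \ref{index} and \eqref{diff}, the left side of \eqref{genus} is \(1\). Dividing by \(2^n\) gives \eqref{sig}.

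For the Todd class, \(f(z)=z/(1-e^{-z})\) and \(zf'/f=1-z/(e^z-1)\). Hence \(\kappa_j=-\beta_j\), and the right side of \eqref{genus} is \(\tau\). The Todd genus of the closed almost complex manifold \(X\) is an integer, being the index of a spin\(^c\) Dirac operator. By Theorem \ref{index}, \(\int_{X_0}\Td\equiv-2^{-n-1}\) mod \(\Z\). This proves \eqref{todd}.
\end{proof}

\section{Integrality and Proof}\label{proof}

We now show that \eqref{sig} makes \(\tau\) too small to satisfy \eqref{todd}, except when \(n=4\). In that case we use Lemma \ref{pone} below, which states that \(\mathcal P^1x=0\) in \(H^8(X,\F_3)\).

\begin{proof}[Proof of Theorem \ref{C}]
Let \((X,D)\) be a counterexample. By Lemma \ref{ring}, \(n=2l\) with \(l\geq2\). The congruence \eqref{todd} implies
\begin{equation}\label{lower}|\tau|\geq2^{-n-1}.\end{equation}

Suppose first that \(l\) is odd, so that \(\beta_l=0\). Then \eqref{sig} states that \((2^n-2)\beta_n(\lambda^2-\frac32)=2^{-n}\). Therefore
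\[\tau=-\beta_n\left(\lambda^2-\tfrac32\right)=-\frac{2^{-n}}{2^n-2},\]
which contradicts \eqref{lower}.

Suppose next that \(l\geq4\) is even. By \eqref{zeta} we have \(\beta_n<0\), and
\[\rho:=\frac{\beta_l^2}{|\beta_n|}=\frac{2\zeta(l)^2}{\zeta(n)}\]
satisfies \(2<\rho<2\zeta(4)^2<3\). Since \(2^l-2\geq\frac78\,2^l\), we have \((2^l-2)^2\rho>\frac32\,2^n\). So \eqref{sig} gives
\begin{align*}
2^{-n}&=|\beta_n|\left[\left((2^l-2)^2\rho-2^n+2\right)\lambda^2+\tfrac32(2^n-2)\right]\\
&\geq2^{n-1}|\beta_n|(\lambda^2+1).
\end{align*}
It follows that
\[|\tau|\leq|\beta_n|\left((\rho+1)\lambda^2+\tfrac32\right)\leq4|\beta_n|(\lambda^2+1)\leq2^{3-2n}.\]
As \(n\geq8\), this again contradicts \eqref{lower}.

Finally let \(l=2\). Here \(\beta_2=1/12\) and \(\beta_4=-1/720\), and \eqref{sig} becomes \(6\lambda^2+21=45\). Thus \(\lambda=\pm2\). (This gives \(\tau=1/32\), so \eqref{todd} does hold.) We have \(p_1=c_1^2-2c_2\) and, rationally, \(Dx=0\). So by Lemma \ref{chern}
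\[\int_Xp_1x=-2\lambda(x,x)=\mp8.\]
This is not divisible by \(3\). By \eqref{wu}, \(\mathcal P^1x\neq0\), contradicting Lemma \ref{pone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Compactify \(W\) to a pair \((X,D)\) as in Section \ref{cap}. By Theorem \ref{C} there is a stable \(J\)-holomorphic map of degree \(0\) and positive Chern number. One of its components is a sphere of positive Chern number. That sphere is nonconstant, so it has positive area. It has degree \(0\), so it lies in \(X\setminus D\), which deformation retracts onto \(W\).
\end{proof}

Corollary \ref{B} follows, since an exact symplectic form vanishes on \(\pi_2(W)\).

\section{Reduced Powers in Dimension Eight}\label{power}

In this section we prove the lemma used in Section \ref{proof}. Let \((X,D)\) be a counterexample with \(n=4\). Then \(X\) is monotone and \(|q|=6\). We work with coefficients in \(\F_3\), and keep the names \(D\) and \(x\) for the reductions of these integral classes.

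\begin{lem}\label{modthree}
The classes \(1,D,D^2,D^3,D^4,x\) form a basis of \(H^*(X,\F_3)\). They satisfy \(Dx=0\) and
\begin{equation}\label{table}D*D^j=D^{j+1}\ \ (0\leq j\leq3),\qquad D*D^4=8qx,\qquad D*x=2q.\end{equation}
Moreover \((D*D^j)_B=0\) for \(j\leq 3\) and every \(B\neq0\).
\end{lem}

\begin{proof}
Since \(D^4=8\,\pt\) is nonzero modulo \(3\), there is an orthogonal splitting \(H^*(X,\F_3)=\F_3[D]/(D^5)\oplus P'\) with \(DP'=0\), exactly as in \eqref{split}. The integers \((x,D^2)\) and \((x,x)\) are \(0\) and \(2\), so \(x\) is a nonzero element of \(P'\). By homogeneity \(D*x\) is a scalar multiple of \(q\). Since \((D*x,\pt)=(x,D*\pt)=2q\), we have \(D*x=2q\).

Let \(y\in P'\) be homogeneous with \(|y|\leq4\). Then \(D*y=cq\) for some \(c\in\F_3\), and
\[2qy=x*D*y=cqx.\]
So \(y\) is a multiple of \(x\). By Poincar\'e duality \(P'=\F_3x\).

The formula for \(D*D^4\) follows from the definition of \(x\). For \(j\leq3\) and \(B\neq0\), homogeneity allows \((D*D^j)_B\) to be nonzero only if \(B\) has degree \(1\) and \(j\) is \(2\) or \(3\). The class is then a multiple of \(D^{j-2}\), so it is detected by its pairing with \(D^{6-j}\). That pairing is \(\langle D,D^j,D^{6-j}\rangle_B\), which vanishes by Lemma \ref{low}(2).
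\end{proof}

\begin{lem}\label{pone}
\(\mathcal P^1x=0\).
\end{lem}

\begin{proof}
Define an \(S\)-linear involution \(\iota\) of \(H^*(X,\F_3)\otimes S[q]\) by
\[\iota(q^dD^j)=(-q)^dD^j,\qquad\iota(q^dx)=-(-q)^dx.\]
By \eqref{table}, \(\iota\) commutes with \(\nabla\). We claim that it also commutes with \(\Psi=Q\Sigma_D\).

The operator \(\Delta=\iota\Psi\iota-\Psi\) is \(S[q]\)-linear of degree \(6\). It commutes with \(\nabla\) by Theorem \ref{qst}(3). Write \(\Delta=\sum_dq^d\Delta_d\), where \(\Delta_d\in\operatorname{End}(H^*(X,\F_3))\otimes S\) has degree \(6-6d\). That algebra is zero in degrees below \(-8\), so \(\Delta_d=0\) for \(d\geq3\). Since \(D\) is integral, \(\St(D)\) is a polynomial in \(D\) and \(t\), and so \(\Delta_0=0\) by Theorem \ref{qst}(1).

Suppose that \(d\in\{1,2\}\) is minimal with \(\Delta_d\neq0\). Let \(N\) denote the cup product with \(D\). The coefficient of \(q^d\) in \([\nabla,\Delta]=0\) is
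\[d\,t\,\Delta_d+[N,\Delta_d]=0.\]
Since \(N\) is nilpotent, so is \([N,\cdot\,]\), and therefore \((d\,t)^m\Delta_d=0\) for large \(m\). But \(d\) is invertible in \(\F_3\) and \(t\) is not a zero divisor. Hence \(\Delta_d=0\). This proves the claim.

By Theorem \ref{qst}(2) and Lemma \ref{modthree}, \(\Psi^j=Q\Sigma_{D^j}\) for \(1\leq j\leq4\), and
\[\Psi^5=q^3\sum_{D\cdot B=1}Q\Sigma_{(D*D^4)_B}.\]
The classes \((D*D^4)_B\) in this sum add up to \(8x\). By Theorem \ref{qst}(1) and the additivity of \(\St\),
\[\Psi^5(1)=8q^3\St(x)+O(q^4).\]
The left side is fixed by \(\iota\), since \(1\) is. As \(q^3\) changes sign under \(\iota\), so does \(\St(x)\). This means that \(\St(x)\in x\otimes S\). In particular \(\St(x)\) has no component in \(H^8(X,\F_3)\otimes S\), so \(\mathcal P^1x=0\).
\end{proof}

\end{document}
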